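# On the critical point and the scaling limit of the symbiotic branching model with transient migration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the symbiotic branching model on $\mathbb Z^d$ with correlation $\varrho\in(0,1]$ and migration attracted by an $\alpha$-stable law. We assume that $d/\alpha-1$ is positive and small; for the discrete fractional Laplacian, at most $\varrho/60$ suffices. The migration is then transient and the formal continuum equation is supercritical. We prove that, at and near an explicit branching rate $\kappa_c$, the rescaled model converges to a continuous, non-Gaussian, measure-valued Markov process, characterized by a martingale problem. At $\kappa_c$ the limit is self-similar. For $\varrho<1$ it has densities, whose law is the exit law of correlated Brownian motions from a quadrant. For $\varrho=1$ it is an analogue of the stochastic heat flow above the critical dimension, and its states are singular.

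As an application, coexistence on the lattice is possible below $\kappa_c$ and impossible at $\kappa_c$. For the parabolic Anderson model, $\kappa_c$ is the exact threshold between weak and strong disorder, and strong disorder holds at the threshold.

*Keywords:* symbiotic branching, parabolic Anderson model, supercritical SPDE, self-duality, coexistence, exit distribution.

## 1. Introduction

The symbiotic branching model of Etheridge and Fleischmann [EF04] describes two migrating populations, each branching at a rate proportional to the local size of the other. On $\mathbb Z^d$ it is the system

$$
\begin{aligned}
du_t(i)&=\mathcal Au_t(i)\,dt+\sqrt{\kappa u_t(i)v_t(i)}\,dB^1_t(i),\\
dv_t(i)&=\mathcal Av_t(i)\,dt+\sqrt{\kappa u_t(i)v_t(i)}\,dB^2_t(i).
\end{aligned}\tag{1.1}
$$

Here $\kappa>0$, and $\mathcal Af(i)=\sum_jJ(j)(f(i+j)-f(i))$ generates a symmetric random walk with summable rates $J$. The Brownian motions at one site have correlation $\varrho$, and different sites are independent. The case $\varrho=0$ is mutually catalytic branching [DP98]. The case $\varrho=1$, $u=v$ is the parabolic Anderson model, whose solution is the partition function of a directed polymer.

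**Convention 1.1.** Throughout, $\varrho\in(0,1]$, and initial conditions are bounded and nonnegative. If $\varrho=1$, the two components of every initial condition are equal.

Blath, Döring and Etheridge [BDE11] related the longtime behavior of (1.1) to a pair $B$ of $\varrho$-correlated Brownian motions. Let $\tau$ be its exit time from the open quadrant, and let $Q_z$ be the law of $B_\tau$ when $B_0=z$. For simple random walk in $d\le2$ and $|\varrho|<1$, they showed that the solution started from a positive constant $z$ converges to a constant state with law $Q_z$. Its $p$th moments stay bounded exactly when

$$p<p(\varrho):=\frac{\pi}{\pi/2+\arcsin\varrho}.$$

Much less is known for transient migration. Let $G$ be the Green function of the walk at the origin. Second moments are bounded below, and grow exponentially above, the value

$$\kappa_c=\frac{2}{\varrho G};$$

see [AD11]. They need not detect the true phase transition. For $\varrho=1$, Greven and den Hollander [GdH07] proved that survival (weak disorder) and extinction (strong disorder) are separated by some $\kappa_*\ge\kappa_c$. For simple random walk in $d\ge3$ this inequality is strict [BGdH11, BS10, BS11], and $\kappa_*$ is not known explicitly. For $\varrho\in(0,1)$ a transition from coexistence to noncoexistence is expected; see [GM22, AM25].

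A related question is whether the model exists in continuous space. If the walk is attracted by an $\alpha$-stable law, the formal limit is

$$\partial_tu=-(-\Delta)^{\alpha/2}u+\sqrt{\kappa uv}\,\dot W^1,\qquad \partial_tv=-(-\Delta)^{\alpha/2}v+\sqrt{\kappa uv}\,\dot W^2,\tag{1.2}$$

with space-time white noises. Classical theory covers $d<\alpha$. In the marginal case $d=\alpha=2$, nontrivial limits were constructed for $\varrho=0$ in [DEF+02, DFM+03], and for $\varrho=1$ by Caravenna, Sun and Zygouras [CSZ23]. The latter is the critical stochastic heat flow; see also [T24, DHP26].

For $d>\alpha$, equation (1.2) is supercritical: magnifying space by a factor $R$ multiplies $\kappa$ by $R^{d-\alpha}$. For directed polymers, renormalization arguments nevertheless predict a scale-invariant, non-Gaussian limit at the transition, slightly above the marginal dimension [CD89, L95]. We know of no earlier construction of this limit on $\mathbb R^d$. The scale-invariant process of Mueller and Tribe [MT04] is similar in spirit, but its noise has long-range correlations.

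In this paper we construct the limit for every $\varrho\in(0,1]$ and use it to locate the transition. Let $\psi(k)=\sum_jJ(j)(1-\cos k\cdot j)$.

**Assumption (A).** We have $d\in\{1,2\}$ and $\psi(k)/|k|^\alpha\to1$ as $k\to0$. There are constants $0<a_-\le a_+$ with $(a_-|k|)^\alpha\le\psi(k)\le(a_+|k|)^\alpha$ on $[-\pi,\pi]^d$, and

$$0<\varepsilon:=\frac d\alpha-1\le\frac{\varrho}{24}\Big(\frac{a_-}{a_+}\Big)^d .$$

**Example.** The discrete fractional Laplacian has $\psi(k)=(\sum_i4\sin^2(k_i/2))^{\alpha/2}$. We may take $a_-=2/\pi$ and $a_+=1$, so (A) holds whenever $0<\varepsilon\le\varrho/60$.

**Remark 1.2.** The numerical bound on $\varepsilon$ is used only in Proposition 4.1 and is not optimal. Some restriction is necessary: if $\varrho=1$ and $\kappa_*>\kappa_c$, then weak disorder holds at $\kappa_c$ and the limit there is deterministic.

Section 2 states the results and Section 3 collects the tools. Section 4 proves a third moment bound at criticality. Section 5 establishes the scaling limit, and Section 6 treats separation of types and the longtime behavior.

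## 2. Results

Assumption (A) is in force from now on. Let $p_t$ and $P_t$ be the kernel and semigroup of the stable process with symbol $|k|^\alpha$. Let $\mathcal M$ be the space of Radon measures on $\mathbb R^d$ with the vague topology. For a pair $\mu=(\mu^1,\mu^2)$ put $\Pi_a\mu=(P_a\mu^1)(P_a\mu^2)$.

### 2.1. The scaling limit

For $\vartheta\in\mathbb R$ define

$$D(\lambda,k)=-\vartheta+\int_0^\infty\!\!\int p_t(x)^2\,\big(1-e^{-\lambda t}\cos k\cdot x\big)\,dx\,dt .$$

Note that $D(\lambda,0)=-\vartheta+c\lambda^\varepsilon$ with $c>0$. By Lemma 3.1 below, there is a measure $T$ on $[0,\infty)\times\mathbb R^d$, symmetric in space, such that

$$\int e^{-\lambda t+ik\cdot x}\,T(dt,dx)=\frac1{D(\lambda,k)}\qquad\text{for large }\lambda .$$

In the next definition a random measure $\Lambda$ replaces the ill-defined product $\kappa uv$ in (1.2).

**Definition 2.1.** A continuous adapted $\mathcal M^2$-valued process $X=(U,V)$, started from a pair $X_0$ of bounded densities, solves $\mathrm{MP}(\varrho,\vartheta)$ if the following holds. There is a random measure $\Lambda$ on $(0,\infty)\times\mathbb R^d$, with $t\mapsto\Lambda((0,t]\times\cdot)$ continuous and adapted, such that:

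**(M1)** For $t>0$ and $\phi\in C_c$, the processes $\langle U_s,P_{t-s}\phi\rangle$ and $\langle V_s,P_{t-s}\phi\rangle$, $s\le t$, are martingales with continuous versions. Two of them, with test functions $\phi,\phi'$, have cross-variation $\int_0^s\!\int P_{t-r}\phi\,P_{t-r}\phi'\,d\Lambda$, multiplied by $\varrho$ if the types differ.

**(M2)** For $s\ge0$ and measurable $h\ge0$ on $(s,\infty)\times\mathbb R^d$,

$$\mathbb E\Big[\int h\,d\Lambda\,\Big|\,\mathcal F_s\Big]=\frac1\varrho\int_0^\infty\! da\int dy\;\Pi_aX_s(y)\int T(db,dw)\,h(s+a+b,y+w).$$

**(M3)** With $S=U+V$, we have $\mathbb E[(P_\theta S_t(x))^3]\le C\theta^{-1/4}$, uniformly in $\theta\in(0,1]$, in $x$, and in $t$ from bounded sets.

For real $N\ge1$, consider (1.1) with rate $\kappa_N$, and set

$$X^N_t=N^{-d}\sum_i\big(u_{N^\alpha t}(i),v_{N^\alpha t}(i)\big)\,\delta_{i/N},\qquad \vartheta_N=\frac{N^{d-\alpha}}{\varrho}\Big(\frac1{\kappa_c}-\frac1{\kappa_N}\Big).$$

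The choice $\kappa_N=\kappa_c$ gives $\vartheta_N=0$.

**Theorem 2.2.** *For every $\vartheta\in\mathbb R$ and every $X_0$, the problem $\mathrm{MP}(\varrho,\vartheta)$ has a solution $X$. It is unique in law and Markov.*

*Suppose that $N\to\infty$, $\vartheta_N\to\vartheta$, and that the lattice initial conditions are uniformly bounded with $X_0^N\to X_0$ vaguely. Then*

$$X^N\Rightarrow X\qquad\text{in }C([0,\infty),\mathcal M^2).$$

*For $R>0$, the process $R^{-d}X_{R^\alpha t}(R\,\cdot)$ solves $\mathrm{MP}(\varrho,R^{d-\alpha}\vartheta)$. In particular, the dynamics is self-similar when $\vartheta=0$.*

Given $\vartheta$, the limit depends on the walk only through $d$ and $\alpha$. It is also nontrivial. Since $1/D(\lambda,0)$ decays polynomially, $T$ charges $[0,t]\times\mathbb R^d$ for every $t>0$. If both types are present initially, (M1) and (M2) therefore show that $\langle U_t,\phi\rangle$ has positive variance for every nonzero $\phi\in C_c^+$. Being nonnegative, it is not Gaussian.

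### 2.2. Densities and separation of types

On a recurrent lattice the exit law appears as $t\to\infty$. In the self-similar limit it appears at every positive time.

**Theorem 2.3.** *Let $X$ solve $\mathrm{MP}(\varrho,0)$ and fix $t>0$. For every $x$, the law of $P_\theta X_t(x)$ converges to $Q_{P_tX_0(x)}$ as $\theta\downarrow0$. Moreover:*

1. *If $\varrho<1$, then almost surely $U_t$ and $V_t$ have densities, and their product vanishes almost everywhere. For almost every $x$, the pair of densities at $x$ has law $Q_{P_tX_0(x)}$.*
2. *If $\varrho=1$, then $U_t$ is almost surely singular with respect to Lebesgue measure.*

Suppose $\varrho<1$ and both types are present. By [BDE11, Theorem 5.1], the densities have finite $p$th moments exactly for $p<p(\varrho)$. Here $p(\varrho)<2$, although the mass of a ball has a finite third moment.

### 2.3. Longtime behavior on the lattice

For finitely supported initial conditions, the total masses $\bar u_t,\bar v_t$ in (1.1) are nonnegative martingales. We say that coexistence is possible if $\mathbb P[\bar u_\infty\bar v_\infty>0]>0$. For $u_0=v_0\equiv1$, let $\gamma_n(\kappa)=\limsup_{t\to\infty}t^{-1}\log\mathbb E[u_t(0)^n]$.

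**Theorem 2.4.**

1. *Let $u_0,v_0$ be nonzero and finitely supported. Coexistence is possible for $\kappa<\kappa_c$. It is impossible for $\kappa=\kappa_c$, where $(\bar u_\infty,\bar v_\infty)$ has law $Q_{(\bar u_0,\bar v_0)}$. If $\varrho=1$, then $\bar u_\infty=0$ almost surely if and only if $\kappa\ge\kappa_c$.*
2. *At $\kappa=\kappa_c$, the solution started from a constant $z$ converges in law, in the product topology, to a constant state with law $Q_z$. If $\varrho<1$ and $z_1z_2>0$, then $\mathbb E[u_t(0)^p]$, $p>1$, is bounded in $t$ if and only if $p<p(\varrho)$.*
3. *Both $\gamma_2$ and $\gamma_3$ vanish for $\kappa\le\kappa_c$ and are positive for $\kappa>\kappa_c$. As $\kappa\downarrow\kappa_c$, both lie between positive multiples of $(\kappa-\kappa_c)^{1/\varepsilon}$.*

Thus at $\kappa_c$ a transient model behaves like the recurrent models of [BDE11]. For $\varrho=1$, the thresholds of [GdH07] for survival, for second moments and for third moments all coincide. Strong disorder at the threshold contrasts with the nearest-neighbor polymer in $d\ge3$, for which Junk and Lacoin [JL24] proved weak disorder at the critical point.

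**Remark 2.5.** For $\varrho<1$ we have no monotonicity in $\kappa$. Theorem 2.4 identifies $\kappa_c$ as the smallest rate at which coexistence fails, but we do not prove that it fails at every larger rate.

## 3. Basic properties and duality

Constants $C,c$ may depend on the model, the initial bounds and a time horizon, but never on $N$.

### 3.1. Basic properties

We use nonnegative weak solutions of (1.1) whose moments of every order are bounded in space, locally uniformly in time. They are obtained by the usual approximation on finite boxes; see [DP98, BDE11], and [CDG04, DM12] for general migration.

On $N^{-1}\mathbb Z^d$ we write $\int dx$ for $N^{-d}\sum_x$. We identify $X^N$ with its density $(u^N,v^N)$ and put $S^N=u^N+v^N$. Fourier integrals run over $[-\pi N,\pi N]^d$, and $dk$ includes the factor $(2\pi)^{-d}$. The rescaled walk has symbol $\psi_N(k)=N^\alpha\psi(k/N)$, kernel $p_t^N(x)=\int e^{ik\cdot x-t\psi_N(k)}dk$ and semigroup $P^N_t$.

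The bounds on $\psi$, the truncation inequality for characteristic functions and dominated convergence give

$$p^N_t(x)\le Ct^{-1-\varepsilon},\qquad\int_{|x|>R}p_t^N(x)\,dx\le CtR^{-\alpha},\qquad\sup_x|p_t^N(x)-p_t(x)|\to0,\tag{3.1}$$

the last locally uniformly in $t>0$. By the Green function representation, $X^N$ satisfies the lattice version of (M1) with

$$\Lambda^N(dt,dx)=\beta_Nu^N_t(x)v^N_t(x)\,dt\,dx,\qquad\beta_N=\kappa_NN^{\alpha-d}.$$

Let $\nu_N(dt,dx)=p_t^N(x)^2\,dt\,dx$. Its Laplace–Fourier transform is

$$g_N(\lambda,k)=\int\frac{dq}{\lambda+\psi_N(q)+\psi_N(k+q)}\in[0,g_N(\lambda,0)].$$

Since $g_N(0,0)=N^{d-\alpha}G/2$, we have $\vartheta_N=g_N(0,0)-1/(\varrho\beta_N)$. Define

$$T_N=\sum_{n\ge0}(\varrho\beta_N)^{n+1}\nu_N^{*n},\qquad D_N(\lambda,k)=\frac1{\varrho\beta_N}-g_N(\lambda,k).$$

If $D_N(\lambda,0)>0$, the transform of $T_N$ is $1/D_N(\lambda,k)$. Otherwise $\int e^{-\lambda t}dT_N=\infty$.

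**Lemma 3.1.** *The lattice version of (M2) holds with $T_N$ in place of $T$. If $\vartheta_N\to\vartheta$, then $D_N(\lambda,k)\to D(\lambda,k)$ for all $\lambda>0$ and $k$. The measure $T$ exists, and $e^{-\lambda t}T_N\to e^{-\lambda t}T$ weakly for large $\lambda$.*

*Proof.* By (M1), the function $\ell(a,x)=\beta_N\mathbb E[u^N_{s+a}(x)v^N_{s+a}(x)\mid\mathcal F_s]$ solves

$$\ell=\beta_N\,P^N_au^N_s\,P^N_av^N_s+\varrho\beta_N\,\nu_N*\ell .$$

Iteration gives (M2). The remainder tends to zero in mean because, for fixed $N$, the time marginal of $\nu_N$ has a bounded density.

Next, $D_N$ is given by the formula for $D$ with $p^N,\vartheta_N$ in place of $p,\vartheta$. The inner integral in that formula is at most

$$p_t^N(0)\big(1-e^{-\lambda t-t\psi_N(k)}\big)\le C_{\lambda,k}\,t^{-1-\varepsilon}(t\wedge1).$$

Dominated convergence shows that $D_N\to D$ and that $D$ is continuous. Since $D(\lambda,0)>0$ for large $\lambda$, the continuity theorem for Laplace–Fourier transforms gives the rest. ∎

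The time change of [BDE11] will be used in the following form.

**Lemma 3.2.** *Let $M=(M^1,M^2)$ be a pair of nonnegative continuous martingales started at $z$, with $[M^1]=[M^2]$ and $[M^1,M^2]=\varrho[M^1]$. On an extended probability space, $M=B_{[M^1]}$ and $[M^1]\le\tau$. Consequently:*

*(a) The total bracket is tight for bounded $z$, and tends to zero in probability as $z_1\wedge z_2\to0$.*

*(b) Fix $z$. If the terminal values of a sequence of such pairs satisfy $M^1\wedge M^2\to0$ in probability, then their laws converge to $Q_z$.*

*Proof.* The representation is [BDE11, Lemma 4.2 and Remark 4.3]. The bracket stops when a coordinate reaches zero, so $[M^1]\le\tau$. This gives (a). In (b), the strong Markov property shows that $\tau-[M^1]\to0$ in probability, and $B$ is continuous. ∎

### 3.2. Dualities

*Moments.* The mixed third moments of (1.1) solve a closed linear system with bounded coefficients and nonnegative off-diagonal entries. This is the colored particle duality of [EF04]. We need only its consequence that

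$$\mathbb E\big[(P^N_\theta S^N_t(x))^3\big]=\sum_{c\in\{1,2\}^3}\int K_c(y_1,y_2,y_3)\prod_{i=1}^3X_0^{N,c_i}(x+y_i)\,dy\tag{3.2}$$

for kernels $K_c\ge0$ that depend on $N,t,\theta$ but not on the initial condition.

*Self-duality.* For $x,y\in\mathbb R^2$ put

$$\langle\!\langle x,y\rangle\!\rangle=\begin{cases}-\sqrt{1-\varrho}\,(x_1+x_2)(y_1+y_2)+i\sqrt{1+\varrho}\,(x_1-x_2)(y_1-y_2),&\varrho<1,\\ -(x_1+x_2)(y_1+y_2),&\varrho=1,\end{cases}$$

and $F(x,y)=\exp\langle\!\langle x,y\rangle\!\rangle$. For a pair of measures and a pair of functions, products are replaced by integrals. On nonnegative arguments, $|F|\le1$. Writing $\langle\!\langle x,y\rangle\!\rangle=x_1w_1+x_2w_2$, one computes

$$w_1^2+2\varrho w_1w_2+w_2^2=c_\varrho\,y_1y_2.\tag{3.3}$$

Here $c_\varrho=8(1-\varrho^2)$ for $\varrho<1$. For $\varrho=1$, where we take $y_1=y_2$, we have $c_1=16$.

Itô's formula and (3.3) give Mytnik's self-duality [M98, EF04, DM12]:

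$$\mathbb E F(X^N_t,Y_0^N)=\mathbb EF(X^N_0,Y^N_t)\tag{3.4}$$

for two lattice solutions with the same rate, the second with summable initial condition. The functions $F(\cdot,\phi)$, $\phi\in(C_c^+)^2$, determine laws on $\mathcal M^2$, and the functions $F(\cdot,y)$ determine laws on the quadrant [M98, DP98]. For $\varrho=1$ they are Laplace functionals, and these statements refer to the diagonal. Finally,

$$\int F(x,y)\,Q_z(dx)=\int F(z,x)\,Q_y(dx).\tag{3.5}$$

This is proved after Proposition 4.4 of [BDE11]. It is trivial for $\varrho=1$, where $Q_z=\delta_0$.

## 4. Third moments

At $\kappa_c$, two dual particles are on the verge of forming a bound state. We show that a third particle does not produce one. Equation (4.2) below is of Skorniakov–Ter-Martirosian type [STM57]. The separation of repeated collisions of one pair from changes of partner is familiar from [DFT94, GQT21, CSZ23]. In those papers, in dimension two, the small parameter is an inverse logarithm. Here it is $\varepsilon/\varrho$.

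**Proposition 4.1.** *For every $\bar\vartheta$ there are $\lambda,C,N_0$ with the following property. If $N\ge N_0$, $\vartheta_N\le\bar\vartheta$ and $u_0=v_0\equiv1$, then*

$$\mathbb E\big[(P_\theta^NS^N_t(x))^3\big]\le Ce^{\lambda t}\theta^{-1/4},\qquad t\ge0,\ 0<\theta\le1 .$$

*Proof.* We omit the index $N$.

*Step 1: the three-particle equation.* Let $b(t,y)=\beta\,\mathbb E[u_t(0)v_t(0)S_t(y)]$. Apply Itô's formula to the product of the martingales $P_{t-r}u_r(0)$, $P_{t-r}v_r(0)$ and $P_{t-r}S_r(y)$. The cross-variation of the first two carries the factor $\varrho$. That of either with the third carries the factor $1+\varrho$. By translation invariance,

$$\frac{b(t,y)}\beta=2+\int_0^t\!dr\iint\Big[\varrho\,p_r(z)^2p_r(w-y)+(1+\varrho)\,p_r(z)p_r(z-y)p_r(w)\Big]b(t-r,w-z)\,dz\,dw.\tag{4.1}$$

The two spatial kernels in (4.1), without their prefactors, map $e^{iq\cdot y}$ respectively to

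$$e^{iq\cdot y}\int e^{-r(\psi(q)+\psi(k)+\psi(k+q))}dk\qquad\text{and}\qquad\int e^{ik\cdot y}e^{-r(\psi(q)+\psi(k)+\psi(k+q))}dk .$$

Since $b$ is bounded on bounded time intervals, it is the sum of the iteration series of (4.1). Hence $b(t,y)=\int e^{ik\cdot y}\,\hat b(t,dk)$ for nonnegative measures $\hat b(t,\cdot)$ that increase with $t$.

Put $\omega=\omega(k)=\lambda+\psi(k)$, where $\lambda\ge1$. By the same series, $L=\int_0^\infty e^{-\lambda t}\hat b(t,\cdot)\,dt$ is the minimal nonnegative solution of

$$\frac{L(dk)}\beta=\frac2\lambda\,\delta_0(dk)+\varrho\,g(\omega,k)L(dk)+(1+\varrho)\Big[\int\frac{L(dq)}{\omega+\psi(q)+\psi(k+q)}\Big]dk.\tag{4.2}$$

*Step 2: a supersolution.* We claim that

$$L(dk)\le A_0\,\delta_0(dk)+A_1\,\omega(k)^{-4/5-\varepsilon}\,dk\tag{4.3}$$

for constants $A_0,A_1$. Since $g(\omega,k)\le g(\omega,0)$, the right-hand side is a supersolution of (4.2) provided that

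$$\varrho D_N(\lambda,0)A_0\ge\frac2\lambda,\qquad\varrho D_N(\omega,0)A_1\omega^{-4/5-\varepsilon}\ge\frac{2A_0}\omega+2A_1I(\omega),\tag{4.4}$$

where $I(\omega)=\int\psi(q)^{-4/5-\varepsilon}(\omega+\psi(q))^{-1}dq$.

The image of $dq$ on $\mathbb R^d$ under $q\mapsto r=(a|q|)^\alpha$ is $c_*a^{-d}r^\varepsilon dr$, with $c_*=c_*(d,\alpha)$. The lower bound on $\psi$ thus gives

$$2I(\omega)\le2c_*a_-^{-d}\int_0^\infty\frac{r^{-4/5}}{\omega+r}\,dr=\frac{2\pi\,c_*a_-^{-d}}{\sin(\pi/5)}\,\omega^{-4/5}\le10.7\,c_*a_-^{-d}\,\omega^{-4/5}.\tag{4.5}$$

We have $\omega\le\lambda+d^{\alpha/2}(a_+\pi N)^\alpha$ and $d^{\alpha/2}<2$. So for $N\ge N_0(\lambda)$, the ball $\{(a_+|q|)^\alpha\le\omega/2\}$ lies in the Fourier domain. The upper bound on $\psi$ then gives

$$
\begin{aligned}
D_N(\omega,0)+\vartheta_N&=\int\frac{\omega\,dq}{2\psi(q)(\omega+2\psi(q))}\\
&\ge\frac{c_*a_+^{-d}}2\int_0^{\omega/2}r^{\varepsilon-1}\Big(1-\frac{2r}\omega\Big)dr=\frac{c_*a_+^{-d}\,\omega^\varepsilon}{2^{1+\varepsilon}\varepsilon(1+\varepsilon)} .
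\end{aligned}
$$

By (A), $\varrho a_+^{-d}/\varepsilon\ge24a_-^{-d}$. Also $\varepsilon\le1/24$, so $2^{1+\varepsilon}(1+\varepsilon)<2.15$. As $24/2.15>11.1$, we may choose $\lambda$, depending on $\bar\vartheta$, so large that

$$\varrho D_N(\omega,0)\ge11\,c_*a_-^{-d}\,\omega^\varepsilon\qquad\text{for all }k.\tag{4.6}$$

Now (4.5), (4.6) and $\omega^{-1}\le\omega^{-4/5}$ yield (4.4), if we choose first $A_0$ and then $A_1$ large. This proves (4.3).

*Step 3: conclusion.* Itô's formula for the cube of $P_{t+\theta-r}S_r(0)$ gives

$$\mathbb E[(P_\theta S_t(0))^3]=8+6(1+\varrho)\int_0^t dr\iint p_{r+\theta}(z)^2p_{r+\theta}(w)\,b(t-r,w-z)\,dz\,dw .$$

This is at most $8+12m(t)$, where

$$m(t)=\int_0^tp_{2(r+\theta)}(0)\int e^{-(r+\theta)\psi(k)}\,\hat b(t-r,dk)\,dr .$$

The function $m$ is increasing, so $m(t)\le\lambda e^{\lambda t}\int_0^\infty e^{-\lambda s}m(s)\,ds$. By (4.3), $\int e^{-r\psi}dL\le C(1+r^{-1/5})$. Therefore

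$$m(t)\le Ce^{\lambda t}\int_0^\infty e^{-\lambda r}(r+\theta)^{-1-\varepsilon}\big(1+(r+\theta)^{-1/5}\big)dr\le Ce^{\lambda t}\theta^{-1/5-\varepsilon}.$$

Since $1/5+\varepsilon<1/4$, the proof is complete. ∎

Let $\mathcal W$ be the space of continuous functions with $\|\phi\|_{\mathcal W}=\sum_{j\in\mathbb Z^d}\sup_{j+[0,1]^d}|\phi|<\infty$. It contains $C_c$ and every $p_\theta$.

**Corollary 4.2.** *Suppose that $\vartheta_N$ and the initial conditions are bounded. For large $N$, bounded $t$ and $\theta\le1$,*

$$\mathbb E[(P^N_\theta S^N_t(x))^3]\le C\theta^{-1/4},\qquad\mathbb E|\langle S_t^N,\phi\rangle|^3\le C\|\phi\|_{\mathcal W}^3 .\tag{4.7}$$

*If $X_0^N$ is the restriction of a fixed pair in $\mathcal W$, then also*

$$\mathbb E\|P^N_\theta S^N_t\|_{L^2(dx)}^3\le C\theta^{-3/16}.\tag{4.8}$$

*Proof.* The first bound follows from (3.2) and Proposition 4.1. By (3.1), the mass of a unit cube containing $x$ is at most $CP_1^NS_t^N(x)$. This gives the second bound.

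For (4.8), let $\phi=S^N_0$ and $f=P^N_\theta S^N_t$. Integrating (3.2) over $x$ and using Hölder's inequality gives $\mathbb E\int f^3\le C\theta^{-1/4}\int\phi^3$.

The third moment of the total mass $\int f$ increases if the initial condition is replaced by $(\phi,\phi)$. By (3.4), applied to multiples of $(\phi,\phi)$, the total mass then has the law of $\langle S_t^N,\phi\rangle$ under the initial condition $(1,1)$. Hence $\mathbb E(\int f)^3\le C$. Finally,

$$\mathbb E\|f\|_{L^2}^3\le\mathbb E\Big[\Big(\int f\Big)^{3/4}\Big(\int f^3\Big)^{3/4}\Big]\le\Big(\mathbb E\Big(\int f\Big)^3\Big)^{1/4}\Big(\mathbb E\int f^3\Big)^{3/4}.\qquad∎$$

## 5. The scaling limit

In this section $\|\cdot\|_q$ denotes the norm of $L^q(\mathbb P)$. For a nonnegative continuous martingale $M$, the inequalities of Burkholder–Davis–Gundy (BDG) and Doob give

$$\|[M]_t\|_{3/2}\le C\|M_t\|_3^2 .\tag{5.1}$$

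The same bound holds for continuous martingales in a Hilbert space, with the trace of the bracket on the left and the Hilbert norm of $M_t$ on the right.

### 5.1. Limit points

**Proposition 5.1.** *Under the hypotheses of Theorem 2.2, $(X^N,\Lambda^N)$ is tight, and every limit point solves $\mathrm{MP}(\varrho,\vartheta)$. If the initial conditions are restrictions of a pair in $\mathcal W$, limit points also satisfy (4.8).*

*Proof. Step 1: tightness.* We first show that for a unit cube $K$ and $\delta\le1$,

$$\|\Lambda^N([s,s+\delta]\times K)\|_{3/2}\le C\delta^{5/6}.\tag{5.2}$$

Let $\delta\ge N^{-\alpha}$. By (3.1) there is $R$ such that $p_a^N$ has mass at least $1/2$ in $\{|x|\le R\delta^{1/\alpha}\}$ for all $a\in[\delta,2\delta]$. By Cauchy–Schwarz, $\int_{|x|\le R}p_a^N(x)^2dx\ge c/\delta$.

Let $m(x)$ be the bracket of $r\mapsto P^N_{s+2\delta-r}u^N_r(x)$ over $[s,s+\delta]$. It follows that

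$$\Lambda^N([s,s+\delta]\times K)\le C\delta\int_{\operatorname{dist}(x,K)\le R}m(x)\,dx .$$

By (5.1) and (4.7), $\|m(x)\|_{3/2}\le C\delta^{-1/6}$, which proves (5.2) in this case.

For $\delta<N^{-\alpha}$ we use $S_r^N(x)\le CP^N_{N^{-\alpha}}S^N_r(x)$, which holds because the walk has finite total jump rate. The left-hand side of (5.2) is then at most $C\delta\beta_NN^{\alpha/6}\le C\delta^{5/6}$.

For $\phi\in C_c$ and bounded $r$, (3.1) gives $|P_r^N\phi(x)|^2\le C(1+|x|)^{-2\alpha}$. This is summable over unit cubes, since $2\alpha>d$. By (5.2) and BDG, increments of the martingales in (M1) over a time $\delta$ have third absolute moment at most $C\delta^{5/4}$.

If $\phi\in C_c^1$, then $\|\phi(\cdot+w)-\phi\|_{\mathcal W}\le C(|w|\wedge1)$. With (3.1), this gives $\|P^N_\delta\phi-\phi\|_{\mathcal W}\le C\delta^{1/2}$. Using (4.7) we obtain

$$\mathbb E\big|\langle X^N_{s+\delta},\phi\rangle-\langle X^N_s,\phi\rangle\big|^3\le C\delta^{5/4}.$$

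Kolmogorov's criterion now gives tightness of $X^N$, of $t\mapsto\Lambda^N((0,t]\times\cdot)$, and of each martingale in (M1), all as continuous processes.

*Step 2: identification.* Take a subsequence converging almost surely under a Skorokhod coupling. The mean measures of $X_t^N$ and $\Lambda^N$ have uniformly bounded densities on bounded time intervals. For $\Lambda^N$ this follows from Lemma 3.1. Spatial tails are therefore negligible in $L^1(\mathbb P)$.

By (3.1), the martingales and brackets in (M1) converge in probability to their continuum counterparts. They are bounded in $L^3$ and $L^{3/2}$ respectively. Hence (M1) holds in the filtration generated by $(X,\Lambda)$.

In the same way, for $a>0$ and $y_N\to y$,

$$P_a^NX^N_s(y_N)\to P_aX_s(y)\quad\text{in }L^2(\mathbb P).\tag{5.3}$$

Fatou's lemma gives (M3) and (4.8).

It suffices to prove (M2) for continuous $h$ with compact support. The variables $\int h\,d\Lambda^N$ converge in $L^1$ by (5.2). By Lemma 3.1, the functions $\int T_N(db,dw)\,h(s+a+b,y+w)$ of $(a,y)$ are uniformly bounded and converge locally uniformly. They vanish for large $a$, and their integrals over $\{|y|>R\}$ are uniformly small for large $R$. The factor $P_a^Nu^N_s\,P_a^Nv^N_s(y)$ converges in $L^1$ by (5.3), and its mean is at most $Ca^{-1/6}$. Thus the right-hand side of the lattice version of (M2) also converges in $L^1$. Testing against bounded continuous functionals of the paths up to time $s$ proves (M2). ∎

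### 5.2. Self-duality and uniqueness

The measure $\Lambda$ is not given as a pointwise function of the state, so the usual generator calculation is unavailable. We instead pass from the process to its dual over short time intervals and compare Taylor expansions. Tsai [T24] used a Lindeberg exchange in time to characterize the linear stochastic heat flow. Here self-duality takes the place of the linear flow property. An integrability condition in the role of (M3) also appears in the uniqueness theorem of [DFM+03].

For any solution, the mean measures of $X_t$ and $\Lambda$ have bounded densities on bounded time intervals. Hence (M1) extends to $\phi\in L^1\cap L^2$. By monotone approximation it extends further to every $\phi\ge0$ for which $\langle S_0,P_t\phi\rangle$ and $\mathbb E\int_0^t\!\int(P_{t-r}\phi)^2d\Lambda$ are finite.

**Proposition 5.2.** *Let $X$ be any solution of $\mathrm{MP}(\varrho,\vartheta)$. Let $Y$ be a limit point from Proposition 5.1, started from a nonnegative pair $\phi$ in $\mathcal W$. For $t>0$ put*

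$$\Psi_n(\mu)=\mathbb EF(\mu,P_{(t/n)^2}Y_t).$$

*Then for every $s_0\ge0$,*

$$\Psi_n(X_{s_0})\to\mathbb E[F(X_{s_0+t},\phi)\mid\mathcal F_{s_0}]\qquad\text{in }L^1(\mathbb P).$$

*Proof.* Take $X$ and $Y$ independent. Write $\Lambda_X,\Lambda_Y$ for their random measures, and put $\tilde S=Y^1+Y^2$. By (M2), $\mathbb E\Lambda_Y((0,t]\times\mathbb R^d)<\infty$. By (M3) and (4.8),

$$\sup_x\|P_\theta S_r(x)\|_3^2\le C\theta^{-1/6},\qquad\big\|\,\|P_\theta\tilde S_r\|_{L^2}\big\|_3^2\le C\theta^{-1/8}.\tag{5.4}$$

In particular, conditionally on one process, its smoothed states are almost surely admissible test functions in (M1) for the other.

Let $n$ be large, $\delta=t/n$ and $\delta'=\delta+\delta^2$. Define

$$F_j=F(X_{s_0+j\delta},P_{\delta^2}Y_{t-j\delta}),\qquad0\le j\le n .$$

Fix $j<n$, and put $s=s_0+j\delta$ and $r=t-(j+1)\delta$. Let $\mathcal G$ be generated by $\mathcal F_s$ and by the past of $(Y,\Lambda_Y)$ at time $r$. Set

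$$
\begin{aligned}
A&=\langle\!\langle X_s,P_{\delta'}Y_r\rangle\!\rangle,\\
\xi&=\langle\!\langle X_{s+\delta},P_{\delta^2}Y_r\rangle\!\rangle-A,\\
\eta&=\langle\!\langle P_{\delta^2}X_s,Y_{r+\delta}\rangle\!\rangle-A .
\end{aligned}
$$

Then $F_{j+1}=e^{A+\xi}$ and $F_j=e^{A+\eta}$. By (M1), both $\xi$ and $\eta$ are centered given $\mathcal G$. The numbers $A$, $A+\xi$ and $A+\eta$ have nonpositive real parts. Taylor's formula therefore gives

$$\mathbb E\big|\mathbb E[F_{j+1}-F_j\mid\mathcal G]\big|\le\mathbb E\big|\mathbb E[\xi^2-\eta^2\mid\mathcal G]\big|+\mathbb E|\xi|^3+\mathbb E|\eta|^3 .\tag{5.5}$$

*Step 1: second moments.* For $0\le b\le\delta$ and $0<a<\delta'-b$ put

$$H(a,b,w)=\frac{c_\varrho}\varrho\int\Pi_aX_s(y)\;\Pi_{\delta'-a-b}Y_r(y+w)\,dy .$$

By (M1), (3.3) and (M2), applied to $X$,

$$\mathbb E[\xi^2\mid\mathcal G]=\int_{b\le\delta}T(db,dw)\int_0^{\delta-b}H(a,b,w)\,da .$$

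Apply the same three facts to $Y$, substitute $a\mapsto\delta'-b-a$, and use the symmetry of $T$. This gives

$$\mathbb E[\eta^2\mid\mathcal G]=\int_{b\le\delta}T(db,dw)\int_{\delta^2}^{\delta'-b}H(a,b,w)\,da .$$

The two inner integrals differ only through the intervals of length $\delta^2$ at the two ends of $(0,\delta'-b)$. By independence and (5.4),

$$\mathbb EH(a,b,w)\le Ca^{-1/6}(\delta'-a-b)^{-1/8}.$$

Since $1-\frac16-\frac18=\frac{17}{24}$, the first term on the right of (5.5) is at most $C\delta^{17/12}$.

*Step 2: third moments.* For $\sigma\in[s,s+\delta]$ put $a(\sigma)=s+\delta'-\sigma$. By BDG,

$$\|\xi\|_3^2\le C\Big\|\int_s^{s+\delta}\!\!\int(P_{a(\sigma)}\tilde S_r)^2\,d\Lambda_X\Big\|_{3/2}.$$

Split the time interval into the pieces $I_\theta$ on which $a(\sigma)\in[\theta,2\theta]$, where $\theta=2^i\delta^2\le\delta'$ and $i\ge0$. Let

$$m_\theta(x)=\int_{I_\theta}\!\int p_{a(\sigma)}(x-y)^2\,\Lambda_X(d\sigma,dy).$$

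This is the bracket over $I_\theta$ of the martingale $P_{a(\sigma)}U_\sigma(x)$. At the right endpoint of $I_\theta$ we have $a(\sigma)=\theta$. Hence $\|m_\theta(x)\|_{3/2}\le C\theta^{-1/6}$ by (5.1) and (5.4).

Suppose $a\in[\theta,2\theta]$ and $|x-y|\le\theta^{1/\alpha}$. The standard estimate $p_t(x)\asymp t(t^{1/\alpha}+|x|)^{-d-\alpha}$ gives $p_a(x-y)\ge c\theta^{-d/\alpha}$. It also gives $P_a\mu(y)\le CP_{3\theta}\mu(x)$ for every measure $\mu\ge0$. Averaging over such $x$, we get

$$\int_{I_\theta}\!\int(P_{a(\sigma)}\mu)^2\,d\Lambda_X\le C\theta^{d/\alpha}\int(P_{3\theta}\mu(x))^2\,m_\theta(x)\,dx .\tag{5.6}$$

Take $\mu=\tilde S_r$ and apply Minkowski's inequality conditionally on $Y$. By (5.4) and $d/\alpha\ge1$, the $L^{3/2}$ norm of (5.6) is at most $C\theta^{17/24}$. Summing over $\theta$ gives $\|\xi\|_3^2\le C\delta^{17/24}$.

For $\eta$, use (5.6) on $[r,r+\delta]$ with $\Lambda_Y$ and $\mu=S_s$. Denote the corresponding bracket by $\tilde m_\theta$. Conditioning on $(Y,\Lambda_Y)$ again, the $L^{3/2}$ norm is at most

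$$C\theta\,\sup_x\|P_{3\theta}S_s(x)\|_3^2\;\Big\|\int\tilde m_\theta(x)\,dx\Big\|_{3/2}.$$

The integral of $\tilde m_\theta$ is the trace bracket, over the piece in question, of the $L^2(dx)$-valued martingale $P_{r+\delta'-\sigma}Y^1_\sigma$. By (5.1) and (5.4), its norm is at most $C\theta^{-1/8}$. Hence also $\|\eta\|_3^2\le C\delta^{17/24}$.

*Step 3: summation.* By Steps 1 and 2, the right-hand side of (5.5) is at most $C\delta^{17/16}$. Summing over $j$ gives

$$\mathbb E\big|\mathbb E[F_n-F_0\mid\mathcal F_{s_0}]\big|\le C\delta^{1/16}.$$

We have $\mathbb E[F_0\mid\mathcal F_{s_0}]=\Psi_n(X_{s_0})$. Moreover $F_n\to F(X_{s_0+t},\phi)$ in $L^1(\mathbb P)$, because $P_{\delta^2}\phi\to\phi$ in $L^1(dx)$. ∎

*Proof of Theorem 2.2.* Existence follows from Proposition 5.1, with cell averages of $X_0$ as lattice initial conditions.

The functions $\Psi_n$ do not depend on the solution $X$, and the functions $F(\cdot,\phi)$ determine laws. Proposition 5.2 therefore gives the Markov property. It also shows that the law of $(X_{t_1},\dots,X_{t_k})$ determines that of $(X_{t_1},\dots,X_{t_{k+1}})$. Uniqueness follows by induction, and tightness then gives convergence.

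For the last assertion, view the same lattice process at scale $RN$ instead of $N$. This multiplies $\vartheta_N$ by $R^{d-\alpha}$. ∎

## 6. Separation of types and longtime behavior

### 6.1. Proof of Theorem 2.3

We use Lebesgue's differentiation theorem in the following form. Let $\int p_1\,d\mu<\infty$, and let $\mu(x)$ be the density of the absolutely continuous part of $\mu$. Then for almost every $x$,

$$\int p_\theta(x-y)\,\big|\mu(dy)-\mu(x)\,dy\big|\to0\qquad\text{as }\theta\downarrow0.\tag{6.1}$$

*Step 1: constant initial conditions.* Let $X_0\equiv z$. By uniqueness, the law of $X$ is translation invariant. Hence (6.1) holds almost surely for $\mu=X_1$ at $x=0$. Call the limiting density $Z$.

Put $f(x)=F(x,(1,1))=e^{-c(x_1+x_2)}$, where $c>0$, and define

$$\Phi(z,\theta)=\mathbb E^zf(P_\theta X_1(0)).$$

Self-similarity gives $\mathbb E^zf(P_\theta X_t(0))=\Phi(z,\theta/t)$. Consequently

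$$\mathbb E^zf(P_\theta X_{1+\theta}(0))=\Phi\Big(z,\frac\theta{1+\theta}\Big)\to\mathbb Ef(Z)\qquad\text{as }\theta\downarrow0.\tag{6.2}$$

We compute this limit a second way, using Proposition 5.2 with $s_0=1$, $t=\theta$ and $\phi=(p_\theta,p_\theta)$. For a constant pair $z'$, the value $\Psi_n(z')$ does not depend on $n$. By the same proposition and self-similarity, it equals $\Phi(z',1)$. The exponential is Lipschitz on the left half-plane, and each component of $Y_\theta$ has mean density $p_{2\theta}$. Thus, for large $n$,

$$|\Psi_n(X_1)-\Phi(Z,1)|\le C\int p_\theta(y)\,\big|X_1(dy)-Z\,dy\big| .$$

Let $n\to\infty$ and then $\theta\downarrow0$. By (6.1) and bounded convergence, the limit in (6.2) equals $\mathbb E\Phi(Z,1)$. Therefore

$$\mathbb E\Phi(Z,1)=\mathbb Ef(Z).$$

By Jensen's inequality, $\Phi(z',1)\ge f(z')$. The inequality is strict if $z_1'z_2'>0$, since $P_1S_1(0)$ then has positive variance. Hence $Z_1Z_2=0$ almost surely.

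Apply Lemma 3.2(b) to the martingales $P_{1+\theta-s}X_s(0)$, $s\le1$. It shows that $Z$ has law $Q_z$. By scaling and translation, the first assertion of the theorem holds for constant initial conditions.

*Step 2: general initial conditions.* Fix $x$ and a point $y$ of the quadrant. Let $Y^\theta$ be the solution started from $y\,p_\theta(x-\cdot)$, with total masses $\bar Y^\theta$ and random measure $\Lambda^\theta$. Property (M1) holds for $Y^\theta$ with all bounded test functions. For $r>0$ and any $z$, Proposition 5.2, Step 1 and (3.5) give

$$\mathbb EF(z,\bar Y^\theta_r)=\mathbb E^zF(P_\theta X_r(x),y)\to\int F(\cdot,y)\,dQ_z=\int F(z,\cdot)\,dQ_y .\tag{6.3}$$

So the law of $\bar Y_r^\theta$ converges to $Q_y$, and its smaller coordinate tends to zero in probability. By Lemma 3.2(a), the total mass of $\Lambda^\theta$ is tight, and $\Lambda^\theta([r,\infty)\times\mathbb R^d)\to0$ in probability.

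Next fix $R>0$, and let $g$ be the indicator of $\{w:|w-x|>R/2\}$. The martingale pair $\langle Y_s^\theta,P_{r-s}g\rangle$ starts from a value of size at most $C(r+\theta)R^{-\alpha}$. For small $r$, its bracket is at least $\frac14\Lambda^\theta((0,r]\times\{|w-x|>R\})$. Apply Lemma 3.2(a) once more, letting $\theta\downarrow0$ and then $r\downarrow0$. We conclude that the mass of $\Lambda^\theta$ outside any neighborhood of $(0,x)$ tends to zero in probability.

Now take $z=P_tX_0(x)$. For $\zeta>0$ consider the martingale

$$s\mapsto\langle\!\langle P_{t+\zeta-s}X_0-z,\;Y^\theta_s\rangle\!\rangle,\qquad s\le t .$$

Its initial value tends to zero as $\theta,\zeta\to0$. The brackets of its real and imaginary parts are bounded by

$$C\int_0^t\!\!\int|P_{t+\zeta-s}X_0(w)-z|^2\,\Lambda^\theta(ds,dw).$$

The integrand is bounded and tends to zero as $(\zeta,s,w)\to(0,0,x)$. So the terminal value of the martingale tends to zero in probability as $\theta,\zeta\to0$. By Proposition 5.2 and (6.3),

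$$\mathbb EF(P_\theta X_t(x),y)=\mathbb EF(z,\bar Y_t^\theta)+o(1)\to\int F(\cdot,y)\,dQ_z .$$

First moments give tightness, so the law of $P_\theta X_t(x)$ converges to $Q_z$.

*Step 3: densities.* By (6.1), the density of the absolutely continuous part of $X_t$ has law $Q_{P_tX_0(x)}$ at almost every $x$. For $\varrho=1$ this law is $\delta_0$, so $U_t$ is singular.

For $\varrho<1$ we have $p(\varrho)>1$, so $\mathbb E\tau^{1/2}<\infty$ by [BDE11, Theorem 5.1]. Hence $Q_z$ has mean $z$. The absolutely continuous part thus carries the whole mean of $X_t$, and the singular part vanishes. The product of the densities is zero because $Q_z$ is concentrated on the axes. ∎

### 6.2. Proof of Theorem 2.4

*Part 2.* Let $\kappa=\kappa_c$, and let $\phi$ be a finitely supported probability vector on $\mathbb Z^d$. Put

$$W_t=\sum_j\phi(j)(u_t(j),v_t(j)),\qquad m(x)=x_1\wedge x_2\wedge1.$$

Write $t=(1+\theta)N^\alpha$. Since $m$ is concave, conditioning at time $N^\alpha$ and using (5.3) gives

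$$\mathbb Em(W_t)\le\mathbb Em\Big(\sum_j\phi(j)P^N_\theta X_1^N(j/N)\Big)\to\mathbb Em(P_\theta X_1(0))\qquad\text{as }t\to\infty .$$

The right-hand side tends to zero as $\theta\downarrow0$, by Theorem 2.3. Moreover, $W_t$ is the terminal value of a pair as in Lemma 3.2, started at $z$. Hence its law converges to $Q_z$.

Let $(A,A')$ be a limit point in law of the states at two given sites. We have just shown that $A$, $A'$ and $(A+A')/2$ all have law $Q_z$. Strict convexity of the bounded function $e^{-x_1}+e^{-x_2}$ forces $A=A'$. This proves the convergence.

For $p<p(\varrho)$, the moments are bounded by Lemma 3.2, BDG and $\mathbb E\tau^{p/2}<\infty$. For $p\ge p(\varrho)$, each coordinate of $Q_z$ has infinite $p$th moment, so the moments diverge by Fatou's lemma. Both facts about $B$ are in [BDE11, Section 5.1].

*Part 1.* If $\kappa<\kappa_c$, the measure $T_1$ of the unscaled model has finite mass $|T_1|$. By Lemma 3.1, the expected total bracket of $\bar u$ is

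$$\frac{|T_1|}\varrho\int_0^\infty\langle P^1_tu_0,P^1_tv_0\rangle\,dt\le\frac{|T_1|\,G}{2\varrho}\,\bar u_0\bar v_0<\infty .$$

So the total masses converge in $L^2$. Since $\varrho>0$, we get $\mathbb E[\bar u_\infty\bar v_\infty]\ge\bar u_0\bar v_0>0$.

If $\kappa=\kappa_c$, then (3.4), Part 2 and (3.5) give, for every $z$,

$$\mathbb EF\big(z,(\bar u_\infty,\bar v_\infty)\big)=\int F\big(\cdot,(\bar u_0,\bar v_0)\big)\,dQ_z=\int F(z,\cdot)\,dQ_{(\bar u_0,\bar v_0)} .$$

This identifies the limit law, which is concentrated on the axes.

Finally, let $\varrho=1$ and $\kappa>\kappa_c$. Write the driving noise as $\sqrt{\kappa_c}\,B'+\sqrt{\kappa-\kappa_c}\,B''$ with independent families $B',B''$. The equation is linear, so the conditional expectation of the solution given $B'$ is the solution at rate $\kappa_c$. The total mass of the latter tends to zero. By Fatou's lemma, so does the total mass at rate $\kappa$.

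*Part 3.* If $\kappa\le\kappa_c$, then $\vartheta_N\le0$ for every $N$. Proposition 4.1 with $\theta=N^{-\alpha}$ gives $\gamma_3\le\lambda N^{-\alpha}$ for all large $N$. Since $0\le\frac32\gamma_2\le\gamma_3$, both exponents vanish.

For lower bounds, symmetry and Lemma 3.1 give

$$\mathbb E[u^N_t(0)^2]\ge\mathbb E[u^N_t(0)v^N_t(0)]=\frac{T_N([0,t]\times\mathbb R^d)}{\varrho\beta_N}.$$

Thus $\gamma_2\ge\lambda'N^{-\alpha}$ whenever $D_N(\lambda',0)\le0$. For $\kappa>\kappa_c$ this holds with $N=1$ and some $\lambda'>0$, so both exponents are positive.

As $\kappa\downarrow\kappa_c$, choose $N$ such that $\vartheta_N=1$. Then $N^{-\alpha}$ is comparable to $(\kappa-\kappa_c)^{1/\varepsilon}$. By Lemma 3.1, $D_N(\lambda',0)\to-1+c(\lambda')^\varepsilon$, which is negative for a small fixed $\lambda'$. Together with Proposition 4.1 this gives

$$\lambda'N^{-\alpha}\le\gamma_2\le\tfrac23\gamma_3\le\lambda N^{-\alpha}.\qquad∎$$
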